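# The exact cost of privacy for synthetic data, multivariate distribution functions and continual linear queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the least error with which an arbitrary family of linear queries can be released at each of $T$ time steps under differential privacy. The result covers every $\ell_p$ loss, $1\le p\le\infty$, and both pure and approximate privacy. The bounds match whenever the query matrix has size polynomial in $T$ and the dataset is large enough. Two basic problems follow. First, for every fixed $d$, the optimal Kolmogorov–Smirnov error of $\varepsilon$-private synthetic data on $[N]^d$, equivalently of orthogonal range counting, is $\Theta(\log^{d+1}N/(\varepsilon n))$ when $\varepsilon n\ge N^{\Omega(1)}$. Second, the optimal Wasserstein error of $\varepsilon$-private synthetic data on an interval is $\Theta(\log^{3/2}(\varepsilon n)/(\varepsilon n))$. Thus the logarithmic factor of Boedihardjo, Strohmer and Vershynin is necessary. The lower bounds hold for arbitrary mechanisms.

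## 1. Introduction

Wasserman and Zhou [WZ] asked how close differentially private synthetic data can be to the distribution they replace. Menicucci, Beraha, Favaro and Lazzarini [MBFL] study this question for discrete data, and compare their mechanism with that of [BSV] up to logarithmic factors. The best possible error was unknown in two basic cases: Wasserstein distance on an interval, and Kolmogorov–Smirnov distance in dimension at least two. We derive both from a theorem about arbitrary linear queries.

A mechanism $\mathcal M$ is $(\varepsilon,\delta)$-DP if $\Pr[\mathcal M(x)\in E]\le e^\varepsilon\Pr[\mathcal M(x')\in E]+\delta$ for all events $E$ and all neighbouring datasets $x,x'$. Throughout,
$$0<\varepsilon\le1,\qquad 0\le\delta\le\tfrac12,\qquad \eta=\varepsilon+\delta,\qquad \Lambda=\log(2+\varepsilon/\delta),$$
with $\Lambda=\infty$ when $\delta=0$. The norm $\|\cdot\|_p$ of an array is taken with respect to the uniform probability on its indices. We write $|\cdot|$ for the Euclidean norm and $a\wedge b=\min(a,b)$.

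### 1.1 Results

Let $W\in\mathbb R^{m\times D}$ and $T\ge2$. A record consists of a time $t\in[T]$ and a type $v\in[D]$. A dataset is a histogram $x\in\mathbb N^{[T]\times[D]}$ with at most $n$ records. Neighbours differ by adding or removing one record. We wish to release
$$(\mathcal A_Wx)(t,s)=\sum_{t'\le t}\sum_v W(s,v)\,x(t',v),\qquad t\in[T],\ s\in[m].$$
Let $\mathrm{err}_p=\inf_{\mathcal M}\max_x\mathbb E\|\mathcal M(x)-\mathcal A_Wx\|_p$, where the infimum is over all $(\varepsilon,\delta)$-DP mechanisms.

A *factorization* of $W$ is a family of Euclidean vectors with $W(s,v)=\langle l_s,r_v\rangle$. Put
$$\Gamma_p(W)=\min\big\{\,\big\|(|l_s|)_{s\in[m]}\big\|_p:\ W(s,v)=\langle l_s,r_v\rangle,\ \max_v|r_v|\le1\big\}.$$
Thus $\Gamma_\infty$ is the usual factorization norm $\gamma_2$.

**Theorem 1 (continual linear queries).** There are universal constants $c,C>0$ such that, for every $W$ and every $1\le p\le\infty$,
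$$\mathrm{err}_p\le \frac C\eta\,\Gamma_p(W)\,\log T\,\sqrt{(p\wedge\log mT)\,(\Lambda\wedge\log DT)} .$$
If $L_*:=\log\min\{T,\eta n/D\}\ge C$, then also
$$\mathrm{err}_p\ge \frac c\eta\,\Gamma_p(W)\,L_*\sqrt{(p\wedge L_*)\,(\Lambda\wedge L_*)} .$$

If $m,D\le T^a$, $\eta n\ge DT^{1/a}$ and $T$ is large, the two bounds agree up to a factor depending only on $a$. The lower bound allows the mechanism to see the whole stream in advance. The upper bound adds data-independent noise, so it can be run online.

In the next two theorems a dataset $X$ is a multiset of exactly $n$ records, and neighbours differ by replacing one record. (Ordered datasets reduce to this case by a random shuffle.) For records in $[N]^d$, $N\ge2$, let $F_X(t)$ be the fraction of records that are coordinatewise at most $t$. Let
$$R_p=\inf_{\mathcal M}\max_X\mathbb E\|\mathcal M(X)-F_X\|_p .$$
Requiring the output to be $F_Z$ for a synthetic dataset $Z$ of $n$ records changes $R_p$ by a factor of at most 2, since any output can be replaced by a nearest $F_Z$. By inclusion–exclusion, $R_\infty$ is within a factor $2^d$ of the optimal error for all axis-parallel boxes.

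**Theorem 2 (distribution functions).** Fix $d\ge1$.

(a) If $\eta n\ge N^{1/a}$ and $N\ge N_0(a,d)$, then for every $1\le p\le\infty$,
$$R_p\ \asymp_{a,d}\ \frac{\log^dN\,\sqrt{(p\wedge\log N)(\Lambda\wedge\log N)}}{\eta n}.$$

(b) If $\delta=0$, then for all $N\ge2$ and $n\ge1$,
$$R_\infty\ \asymp_d\ 1\wedge\frac{\log N+\log^{d+1}\min\{N,\,2+\varepsilon n\}}{\varepsilon n}.$$

**Theorem 3 (Wasserstein distance).** Let the records lie in $[0,1]$, with empirical measure $e_X$, and let mechanisms output probability measures on $[0,1]$. If $\eta n\ge C$, then
$$\inf_{\mathcal M}\sup_X\mathbb E\,\mathcal W_1(\mathcal M(X),e_X)\ \asymp\ \frac{\log(\eta n)\sqrt{\Lambda\wedge\log(\eta n)}}{\eta n}.$$
If moreover $\delta=0$ and the records are i.i.d. from an unknown law $\mu$, then
$$\inf_{\mathcal M}\sup_\mu\mathbb E\,\mathcal W_1(\mathcal M(X),\mu)\ \asymp\ \frac1{\sqrt n}+\frac{\log^{3/2}(\varepsilon n)}{\varepsilon n}.$$
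Both rates are attained by synthetic datasets of $n$ records.

### 1.2 Previous results

**One counter.** The case $W=(1)$ is continual counting [DNPR, CSS]. Its mean squared error for fixed $\delta$ was determined in [HUU]. In 2026, Bairaktari, Dahl and Larsen [BDL] determined the maximum error for $\delta=0$ and for small fixed $\delta$. Harrison and Leeman [HL] determined the maximum and mean squared errors for all $\delta\le1/4$. Lower bounds for these losses do not imply lower bounds for $\ell_1$, which is the loss that governs $\mathcal W_1$.

**General queries.** Factorization norms were known to describe the optimal error of approximate privacy up to factors logarithmic in $1/\delta$ and in the number of queries [NTZ, ENU, NT, ZLU]. For the maximum error in Theorem 1, this approach gives a lower bound of order $\gamma_2(W)\log T/\varepsilon$. That is too small by a factor $\sqrt{\log T}$ for fixed $\delta$, and by a factor $\log T$ for pure privacy.

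**Boxes.** Discrepancy gives the lower bound $\log^{d-1}N$ on the maximum error in counts [MN, MNT], and the factorization norm gives $\log^dN$ [MNT, ENU]. The standard upper bounds come from range trees and wavelets [CSS, XWG].

**Wasserstein distance.** On $[0,1]^d$ with $d\ge2$, the pure-privacy rate is $(\varepsilon n)^{-1/d}$ [BSV, HVZ]. For $d=1$, [BSV] proved the upper bound $\log^{3/2}(\varepsilon n)/(\varepsilon n)$ and the lower bound $1/(\varepsilon n)$. An upper bound for approximate privacy appears in [MMRS].

The table shows errors multiplied by $\varepsilon n$, for large $n$ and $d\ge2$.

| Problem | Earlier lower bound | Standard upper bound | This paper |
|---|---|---|---|
| Boxes in $[N]^d$, $\delta=0$ | $\log^dN$ | $\log^{(3d+1)/2}N$ | $\Theta(\log^{d+1}N)$ |
| Boxes in $[N]^d$, fixed $\varepsilon,\delta>0$ | $\log^dN$ | $\log^{d+1/2}N$ | $\Theta(\log^{d+1/2}N)$ |
| $\mathcal W_1$ on $[0,1]$, $\delta=0$ | $1$ | $\log^{3/2}(\varepsilon n)$ | $\Theta(\log^{3/2}(\varepsilon n))$ |

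### 1.3 What is new in the proof

The main contribution is the lower bound in Theorem 1. Its outer structure is that of [HL]: hide a group of records at a random leaf of a 4-ary tree, add up evidence along the path to that leaf, and compare Azuma's inequality with group privacy.

For a general $W$, the evidence is spread over many rows. Duality supplies a linear map that collects it, but this map is controlled only in $L^2$. Applying it first and then invoking the one-counter theorem therefore loses the factor $\sqrt p$, and gives nothing for $p<2$. We proceed in the opposite order, using two new ingredients.

1. A weighted average of quantiles turns a row with $\ell_p$ error $\alpha$ into local measurements with error $\alpha/\sqrt{p\log T}$ (Lemma 4).
2. These measurements must be truncated before they are combined, and truncation can destroy the cancellations in the dual certificate. We truncate with a *sine*. Its Taylor expansion involves only entrywise powers of the query matrix, and all of these are controlled by the factorization norm (Lemmas 5 and 6). The tensor-power device is familiar from Krivine's work on Grothendieck's inequality [K].

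For $\delta>0$, the upper bound is the Gaussian factorization mechanism. For $\delta=0$ we apply to that mechanism an idea of Zou [Z]: a sparse random perturbation of the input turns a curvature bound on the log-likelihood into pure privacy. Lemma 7 gives a short self-contained variant.

## 2. Two standard facts

**Group privacy.** If $x,x'$ are joined by a chain of $k$ neighbouring steps, then
$$\Pr[\mathcal M(x)\in E]\le e^{k\varepsilon}\Pr[\mathcal M(x')\in E]+\delta_k,\qquad \delta_k=\delta\sum_{i=0}^{k-1}e^{i\varepsilon}.$$

**Coarsening.** Suppose that disjoint blocks of queries, all of the same size, cover a fraction $\phi$ of the queries. Suppose also that, on some class of datasets, the true answer is constant on each block. Report the answer of $\mathcal M$ at a uniformly random query of each block. This is a private mechanism for the block-level problem. Its expected $\ell_p$ error is at most $\phi^{-1}$ times that of $\mathcal M$, by Jensen's inequality for $p<\infty$ and trivially for $p=\infty$.

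## 3. The lower bound in Theorem 1

Put $L=\lfloor L_*/\log8\rfloor$. Then $4^L\le T$ and $L4^LD\le\eta n$. Take $4^L$ consecutive time blocks of length $\lfloor T/4^L\rfloor$, and allow records only at the first time of each block. The blocks cover at least half of $[T]$. By coarsening we may therefore assume
$$T=4^L,\qquad n\ge LTD/\eta, \tag{1}$$
with $L$ larger than any prescribed universal constant.

Identify $[T]$ with the leaves of the complete 4-ary tree of depth $L$. An internal node is an interval $I$ with children $I_1,I_2,I_3,I_4$, listed from left to right. Let $\mathbb E_I$ denote expectation over a node obtained by choosing a uniform depth in $\{0,\dots,L-1\}$ and then a uniform node of that depth. For a uniform leaf $t$ and any function $g$,
$$\mathbb E_t\sum_{I:\,t\in I_3}g(I)=\frac L4\,\mathbb E_I\,g(I). \tag{2}$$

### 3.1 Local measurements from quantiles

**Lemma 4.** Let $1\le p\le L/4$. There are functions $\Delta_I:\mathbb R^T\to\mathbb R$, one for each internal node, with the following properties.

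(i) Adding $a\in\mathbb R$ to all coordinates $y_{t'}$ with $t'\ge t$ leaves $\Delta_I(y)$ unchanged if $t\in I_1$, and adds exactly $a$ to it if $t\in I_3$.

(ii) Let $\alpha,\sigma>0$, and let $f$ be the fraction of coordinates with $|y_t|>\alpha$. Then
$$\mathbb E_I\Big[1\wedge\frac{|\Delta_I(y)|}\sigma\Big]\le 8e^pf+\frac{32\,\alpha}{\sigma\sqrt{pL}} .$$

*Proof.* For a node $J$, let $G_J(z)$ be the fraction of $t\in J$ with $y_t>z$. Let $q_J(r)=\inf\{z:G_J(z)\le r\}$, so that $q_J(r)>z$ if and only if $G_J(z)>r$. Set $\beta=e^{-p}/2$ and
$$\mu_J=\frac1p\int_\beta^{1/2}q_J(r)\,\frac{dr}r,\qquad \Delta_I=\mu_{I_4}-\mu_{I_2}.$$
The weight $dr/(pr)$ has total mass 1. Hence adding $a$ to $y$ on all of $J$ adds $a$ to $\mu_J$. This proves (i).

For (ii), fix $z$ and write $g_J=\log(G_J(z)+\beta)$ and $b_I(z)=g_{I_4}-g_{I_2}$. We have
$$e^{g_I}=\tfrac14\sum_{i=1}^4e^{g_{I_i}},\qquad e^{g_{I_2}}+e^{g_{I_4}}=2e^{(g_{I_2}+g_{I_4})/2}\cosh(b_I/2).$$
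The arithmetic–geometric mean inequality gives
$$g_I-\tfrac14\sum_{i=1}^4g_{I_i}\ \ge\ \tfrac12\log\cosh(b_I/2).$$
Apply $L\,\mathbb E_I$. The left side telescopes to the value of $g$ at the root minus its average over the leaves. This is at most $\log\frac{1+\beta}\beta=\log(1+2e^p)\le2p$. By Jensen's inequality,
$$\log\cosh\big(\tfrac12\mathbb E_I|b_I|\big)\le 4p/L\le1 .$$
Since $\log\cosh u\ge u^2/4$ whenever $\log\cosh u\le1$, we obtain
$$\mathbb E_I|b_I(z)|\le8\sqrt{p/L}\qquad\text{for every }z. \tag{3}$$

Call $I$ *clean* if $|y_t|>\alpha$ for at most a fraction $\beta/4$ of the $t\in I$. By Markov's inequality, $I$ fails to be clean with probability at most $4f/\beta=8e^pf$.

If $J$ is a child of a clean node, the corresponding fraction in $J$ is at most $\beta<1/2$. So $q_J(r)\in[-\alpha,\alpha]$ for all $r\in[\beta,1/2]$. Fubini's theorem then gives
$$\mu_J=-\alpha+\frac1p\int_{-\alpha}^\alpha\psi(G_J(z))\,dz,\qquad \psi(u)=\int_\beta^{1/2}\mathbf 1\{u>r\}\,\frac{dr}r .$$
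Almost everywhere on $[0,1]$ we have $0\le\psi'(u)\le2/(u+\beta)$. Hence, for clean $I$,
$$|\Delta_I|\le\frac2p\int_{-\alpha}^\alpha|b_I(z)|\,dz .$$
By (3), the right side has expectation at most $32\alpha/\sqrt{pL}$. ∎

### 3.2 A dual certificate

We may assume that $W\ne0$ and delete its zero rows. This rescales $\Gamma_p(W)$ and the error on the remaining rows by the same factor. The next lemma starts from the usual duality for factorization norms (compare [ENU, NT]). We include the proof because we need it also for $p<2$.

**Lemma 5.** For every $1\le p\le\infty$ there are numbers $w_s>0$, probability vectors $P$ on $[m]$ and $Q$ on $[D]$, and a matrix $K$ indexed by $\operatorname{supp}Q\times\operatorname{supp}P$, with the following properties. Write $V(s,v)=W(s,v)/w_s$.

(a) Every array $Y$ on $[T]\times[m]$ satisfies $\|(w_sY(t,s))\|_p\ge\Gamma_p(W)\,\|Y\|_{L^p(\mathrm{unif}\times P)}$.

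(b) For each integer $j\ge0$, the operator
$$(K_jg)(v)=\sum_sK(v,s)\,V(s,v)^j\,g(s)$$
has norm at most 1 from $L^2(P)$ to $L^2(Q)$.

(c) $K_1\mathbf 1=\mathbf 1$.

*Proof.* Let $\mathcal C$ be the set of $y\in\mathbb R^m$ for which $W$ has a factorization with $|r_v|\le1$ and $|l_s|^2\le y_s$ for all $v,s$. Passing to Gram matrices shows that $\mathcal C$ is closed and convex. Its points have positive coordinates, because $W$ has no zero row.

If $p<\infty$, let $y^*$ minimize $\sum_sy_s^{p/2}$ on $\mathcal C$, and take $P_s\propto(y_s^*)^{p/2}$. Differentiating along segments from $y^*$ gives
$$\sum_sP_s\,y_s/y_s^*\ge1\qquad\text{for all }y\in\mathcal C. \tag{4}$$
If $p=\infty$, take $y_s^*=\Gamma_\infty(W)^2$ for all $s$. Separating $\mathcal C$ from the open orthant $\{y:y_s<y^*_s\ \forall s\}$ gives a probability vector $P$ satisfying (4).

In both cases put $w_s=\sqrt{y_s^*}$. Then (a) holds, and
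$$V(s,v)=\langle l^*_s,r^*_v\rangle\quad\text{for some vectors with }|l_s^*|,|r_v^*|\le1. \tag{5}$$

Now consider the vectors $(|r_v|^2)_v$ that arise from factorizations of $V$ with $\mathbb E_P|l_s|^2\le1$. They form a convex set. By (4) and rescaling, none of them has all coordinates below 1. A second separation gives a probability vector $Q$ with $\mathbb E_Q|r_v|^2\ge1$ on this set. Rescaling again, every factorization of $V$ satisfies
$$\mathbb E_P|l_s|^2\cdot\mathbb E_Q|r_v|^2\ge1. \tag{6}$$

Inequality (6) also holds for factorizations of the block of $V$ on $\operatorname{supp}P\times\operatorname{supp}Q$. Indeed, the rest of $V$ is a sum $B_1+B_2$, where $B_1$ vanishes on the rows in $\operatorname{supp}P$ and $B_2$ vanishes on the columns in $\operatorname{supp}Q$. Append the factorizations $B_1=(B_1/\xi)(\xi\,\mathrm{Id})$ and $B_2=(\xi\,\mathrm{Id})(B_2/\xi)$, and let $\xi\to0$.

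Take a singular value decomposition $U_1\Sigma U_2^{\mathsf T}$ of the block $\big(\sqrt{P_sQ_v}\,V(s,v)\big)$. It yields a factorization of the block of $V$ with $\mathbb E_P|l_s|^2=\mathbb E_Q|r_v|^2=\operatorname{tr}\Sigma$. So $\operatorname{tr}\Sigma\ge1$. Define
$$K(v,s)=(U_1U_2^{\mathsf T})(s,v)\sqrt{P_s/Q_v}.$$
Then $K_0$ is a contraction from $L^2(P)$ to $L^2(Q)$, and $\mathbb E_QK_1\mathbf 1=\operatorname{tr}\Sigma\ge1$.

Applied coordinatewise, $K_0$ is also a contraction on functions with values in a Euclidean space. By (5),
$$(K_jg)(v)=\Big\langle\sum_sK(v,s)\,g(s)\,(l_s^*)^{\otimes j},\ (r_v^*)^{\otimes j}\Big\rangle ,$$
and (b) follows. Finally, $K_1\mathbf 1$ has mean at least 1 and $L^2(Q)$ norm at most 1. This forces (c). ∎

### 3.3 Combining the rows

Let $\chi(z)=\max\{-1,\min\{1,z\}\}$. For $\omega\in\mathbb R^m$, $\theta\in\mathbb R$ and $v\in\operatorname{supp}Q$, define
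$$\Phi_\theta(\omega,v)=\chi\Big(\sum_sK(v,s)\sin\big(\omega_s+\theta V(s,v)\big)\Big).$$
The next lemma says that this bounded statistic increases by almost exactly $\theta$ when $\theta V(\cdot,v)$ is added to $\omega$. It requires only that most coordinates of $\omega$ be small.

**Lemma 6.** If $|\theta|\le1/2$ and $\zeta=(\mathbb E_P[1\wedge|\omega_s|])^{1/2}$, then
$$\mathbb E_{v\sim Q}\big|\Phi_\theta(\omega,v)-\Phi_0(\omega,v)-\theta\big|\le|\theta|\,(6\zeta+|\theta|).$$

*Proof.* Let $z_\theta(v)$ be the sum inside $\chi$. Taylor expansion gives
$$z_\theta=\sum_{j\ge0}\frac{\theta^j}{j!}\,K_j\big[\sin^{(j)}\omega\big].$$
We have $\|\sin\omega\|_{L^2(P)}\le\zeta$ and $\|\cos\omega-1\|_{L^2(P)}\le2\zeta$. So Lemma 5(b,c) gives $\|z_0\|_{L^2(Q)}\le\zeta$ and
$$\|z_\theta-z_0-\theta\|_{L^2(Q)}\le2\zeta|\theta|+\sum_{j\ge2}\frac{|\theta|^j}{j!}\le|\theta|(2\zeta+|\theta|).$$
The function $\chi$ is nondecreasing, 1-Lipschitz, and equal to the identity on $[-1,1]$. Therefore
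$$|\chi(z_\theta)-\chi(z_0)-\theta|\le|z_\theta-z_0-\theta|+|\theta|\,\mathbf 1\{|z_0|>1/2\}.$$
The last event has probability at most $4\zeta^2\le4\zeta$. Taking expectations completes the proof. ∎

### 3.4 The attack

Fix $p$, the objects of Lemma 5, and an $(\varepsilon,\delta)$-DP mechanism. Dividing its output in row $s$ by $w_s$ gives a mechanism $\mathcal M$ for $\mathcal A_V$. Put $\bar p=p\wedge(L/4)$, and use the functions $\Delta_I$ of Lemma 4 with parameter $\bar p$.

**Parameters.** Let $\kappa=10^{-3}$ and $c_1=(\kappa/200)^2$, and assume $L\ge1/c_1$. Let $k$ be the largest integer such that
$$k\varepsilon\le c_1L\qquad\text{and}\qquad\delta_k\le\tfrac12 .$$
Then $k\ge1$ and $k\eta\le c_1L+\frac12\le L$. By maximality,
$$2k\ge k+1\ge\frac1\varepsilon\min\Big\{c_1L,\ \log\Big(1+\frac\varepsilon{2\delta}\Big)\Big\}\gtrsim\frac{\Lambda\wedge L}\eta .$$
(For the last step, treat $\delta\le\varepsilon$ and $\delta>\varepsilon$ separately.) Set
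$$\lambda=\max\{1,k\varepsilon\},\qquad\theta=200\sqrt{\lambda/L},\qquad\sigma=\frac k\theta,\qquad\alpha=\frac{\kappa^2}{64}\,\sigma\sqrt{\bar pL}.$$
Then $\theta\le\kappa$. Since $k/\sqrt\lambda=\min\{k,\sqrt{k/\varepsilon}\}$,
$$\alpha\gtrsim\frac{L\sqrt{\bar p\,(\Lambda\wedge L)}}\eta . \tag{7}$$

Call an array $Y$ *accurate* if
$$\Pr_{t\sim\mathrm{unif},\,s\sim P}\big[\,|Y(t,s)|>\alpha\,\big]\le\frac{\kappa^2}{16}\,e^{-\bar p}.$$
Draw $x$ uniformly from $\{0,k\}^{[T]\times[D]}$. By (1), it has at most $n$ records. Let $Y=\mathcal A_Vx-\mathcal M(x)$.

**Claim.** $Y$ is accurate with probability less than $0.9$.

The claim implies the lower bound. With probability at least $0.1$,
$$\|Y\|_{L^p(\mathrm{unif}\times P)}\ge\|Y\|_{L^{\bar p}(\mathrm{unif}\times P)}\ge\frac{\kappa^2}{16e}\,\alpha ,$$
and it remains to apply Lemma 5(a) and (7).

*Proof of the claim.* Suppose that $Y$ is accurate with probability at least $0.9$.

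*Step 1: the score.* For any array $Z$, let $\omega_I(Z)\in\mathbb R^m$ have coordinates $\Delta_I(Z(\cdot,s))/\sigma$. For $u=(t,v)$ define
$$S_u(Z)=\sum_{I:\,t\in I_3}\Phi_0(\omega_I(Z),v)-\sum_{I:\,t\in I_1}\Phi_0(\omega_I(Z),v).$$
Fix $Z$ and $v$, and reveal the base-4 digits of a uniform leaf $t$ one at a time. Then $S_u(Z)$ is a sum of $L$ martingale differences, each bounded by 1. By Azuma's inequality,
$$\Pr_t\big[\,|S_u(Z)|\ge r\,\big]\le2e^{-r^2/(2L)}\qquad(r>0). \tag{8}$$

Draw $u=(t,v)\sim\mathrm{unif}\times Q$ independently of $x$ and of the mechanism's randomness. Let $x'$ be $x$ with coordinate $u$ switched between $0$ and $k$. Define
$$Y'=\mathcal A_Vx'-\mathcal M(x),\qquad Y''=\mathcal A_Vx'-\mathcal M(x').$$

*Step 2: privacy keeps the score small.* The dataset $x'$ is uniform and independent of $u$. Hence $Y''$ is independent of $u$, and (8) gives
$$\Pr\big[\,|S_u(Y'')|\ge\theta L/8\,\big]\le2e^{-300\lambda}.$$
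Apply group privacy conditionally on $(x,u)$, and then average. This yields
$$\Pr\big[\,|S_u(Y')|\ge\theta L/8\,\big]\le e^\lambda\cdot2e^{-300\lambda}+\tfrac12<0.6 . \tag{9}$$

*Step 3: accuracy makes the score large.* We have
$$Y'(t',s)=Y(t',s)\pm k\,V(s,v)\,\mathbf 1\{t'\ge t\},$$
with one common sign, determined by $x(u)$. Write $\omega_I=\omega_I(Y)$. By Lemma 4(i),

- if $t\in I_1$, then $\omega_I(Y')=\omega_I$;
- if $t\in I_3$, then $\omega_I(Y')=\omega_I\pm\theta V(\cdot,v)$.

Let $\nu(t)$ be the number of nodes $I$ with $t\in I_3$. For either sign,
$$|S_u(Y')|\ge\theta\,\nu(t)-|S_u(Y)|-E_u, \tag{10}$$
where
$$E_u=\sum_{I:\,t\in I_3}\ \sum_{\theta'\in\{\theta,-\theta\}}\big|\Phi_{\theta'}(\omega_I,v)-\Phi_0(\omega_I,v)-\theta'\big| .$$

Condition on an accurate value of $Y$. The law of $u$ is unchanged. Apply Lemma 4(ii) to each row and average over $s\sim P$ to get
$$\mathbb E_I\,\mathbb E_P\big[1\wedge|\omega_{I,s}|\big]\le\tfrac12\kappa^2+\tfrac12\kappa^2=\kappa^2 .$$
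We now bound the three terms in (10).

- By (2), Lemma 6 and Jensen's inequality, $\mathbb E\,E_u\le\frac L4\cdot2\cdot7\kappa\theta$. Hence $E_u>\theta L/20$ with probability at most $70\kappa=0.07$.
- The variable $\nu(t)$ is binomial with parameters $L$ and $1/4$. By Chebyshev's inequality, $\nu(t)<L/5$ with probability at most $75/L\le0.01$.
- By (8), $|S_u(Y)|>\theta L/40$ with probability at most $2e^{-12\lambda}\le0.01$.

Outside these three events, (10) gives
$$|S_u(Y')|\ge\theta L\big(\tfrac15-\tfrac1{40}-\tfrac1{20}\big)=\theta L/8 .$$
So the probability in (9) is at least $0.9\cdot0.91>0.8$, a contradiction. This proves the claim and the lower bound in Theorem 1. ∎

## 4. The upper bound in Theorem 1

**Lemma 7.** Let $B$ be a matrix with $M$ columns $b_u$, each of norm at most 1. Let $G$ be a standard Gaussian vector.

(a) If $\delta>0$, then $x\mapsto Bx+\sigma G$ is $(\varepsilon,\delta)$-DP for some $\sigma\lesssim\sqrt\Lambda/\eta$.

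(b) Put $h=2\log(4M)/\varepsilon$ and $\sigma=\sqrt{2\log(4M)}/\varepsilon$. Let $\Pr[J=j]=2^{-j-1}$ for $j\ge0$. Let $\xi$ be the sum of $J$ independent uniform elements of $\{\pm he_u:u\in[M]\}$, independent of $G$. Then $x\mapsto B(x+\xi)+\sigma G$ is $(\varepsilon,0)$-DP.

*Proof.* (a) This is standard. With $a=1/\sigma$, the mechanism is $(\varepsilon,\delta)$-DP as soon as $\mathbb E(ag+a^2/2-\varepsilon)_+\le\delta$, where $g\sim N(0,1)$. If $\delta\ge\varepsilon$, take $a=\delta$. Otherwise take $a=\varepsilon/\sqrt{8\Lambda}$. The expectation is then at most $a\,\mathbb E(g-\sqrt{2\Lambda})_+\le\varepsilon e^{-\Lambda}\le\delta$.

(b) Let $f$ be the density of $B\xi+\sigma G$, and let $\varphi$ be the density of $\sigma G$. Since $J$ is memoryless,
$$f(y)=\tfrac12\varphi(y)+\frac1{4M}\sum_u\big(f(y+hb_u)+f(y-hb_u)\big).$$
Hence $f(y+hb)\le4Mf(y)$ for every $y$ and every $b=\pm b_u$.

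The density $f$ is a mixture of translates of $\varphi$. So $f(y)e^{|y|^2/(2\sigma^2)}$ is a positive combination of exponentials of linear functions, and is log-convex. It follows that $\rho(r)=\log f(y+rb)+r^2/(2\sigma^2)$ is convex in $r$. As $h\ge1$,
$$\log\frac{f(y+b)}{f(y)}\le\rho(1)-\rho(0)\le\frac{\rho(h)-\rho(0)}h\le\frac{\log(4M)}h+\frac h{2\sigma^2}=\varepsilon .\qquad∎$$

Let $A_T(t,t')=\mathbf 1\{t'\le t\}$. Each point of $[T]$ lies in $O(\log T)$ dyadic intervals of length at most $T$, and each prefix is a disjoint union of $O(\log T)$ such intervals. Hence
$$\Gamma_\infty(A_T)\lesssim\log T. \tag{11}$$
Take the tensor product of this factorization with a factorization $(l_s,r_v)$ attaining $\Gamma_p(W)$. We obtain $\mathcal A_W=UB$, where the $DT$ columns of $B$ have norm at most 1, and row $(t,s)$ of $U$ has norm $O(|l_s|\log T)$.

Apply $U$ to the output of Lemma 7. The error is $\sigma UG$ in case (a), and $\sigma UG+\mathcal A_W\xi$ in case (b). The Gaussian moment bound and the bound on the maximum of $mT$ Gaussians give
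$$\mathbb E\|UG\|_p\lesssim\Gamma_p(W)\log T\,\sqrt{p\wedge\log mT}.$$
Since $|W(s,v)|\le|l_s|$ and $\mathbb EJ=1$, we have $\mathbb E\|\mathcal A_W\xi\|_p\le h\,\Gamma_p(W)$.

When $D\le T^{O(1)}$ this last term is already of lower order. To cover every $D$, we make the spikes rarer. Replace the law of $J$ by $\Pr[J=j]=(1-\pi_0)\pi_0^j$ with $\pi_0=1/(2M)$. The proof of Lemma 7(b) is unchanged, except that $4M$ becomes $2M/\pi_0=4M^2$ in the density bound and in the definitions of $h$ and $\sigma$. Now $\mathbb EJ\le1/M$, so
$$\mathbb E\|\mathcal A_W\xi\|_p\le\frac hM\,\Gamma_p(W)\lesssim\frac{\Gamma_p(W)}\varepsilon,\qquad\sigma\lesssim\frac{\sqrt{\log DT}}\varepsilon .$$

If $\Lambda\le\log(2DT)$, use case (a). Otherwise $\delta<\varepsilon$, so $\eta\le2\varepsilon$, and we use the pure mechanism. This completes the proof of Theorem 1. ∎

These mechanisms are defined and private on all histograms. With parameters $(\varepsilon/2,\delta/3)$ they are therefore $(\varepsilon,\delta)$-DP under replacement of a record, by group privacy.

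## 5. Proof of Theorem 2

The unnormalized distribution function $nF_X$ on $[N]^d$ equals $\mathcal A_Wx$, with $T=N$ and $W=A_N^{\otimes(d-1)}$.

**Lemma 8.** For fixed $j\ge0$ and all $1\le p\le\infty$, we have $\Gamma_p(A_N^{\otimes j})\lesssim_j\log^jN$. For even $N\ge4$, also $\Gamma_p(A_N^{\otimes j})\gtrsim_j\log^jN$.

*Proof.* The upper bound follows by taking tensor powers in (11). Since $\Gamma_p$ increases with $p$, it suffices to prove the lower bound for $p=1$ and $j\ge1$.

Let $H(s,v)=\prod_{i=1}^j(s_i-v_i)^{-1}$, with $H(s,v)=0$ if some $s_i=v_i$. Hilbert's inequality [HLP] states that the matrix $((a-b)^{-1})_{a\ne b}$, with zero diagonal, has operator norm at most $\pi$. So $H$ has operator norm at most $\pi^j$. Moreover,
$$\sum_vH(s,v)A_N^{\otimes j}(s,v)=\prod_{i=1}^j\sum_{r=1}^{s_i-1}\frac1r\ \ge\ \prod_{i=1}^j\log s_i .$$

Take a factorization attaining $\Gamma=\Gamma_1(A_N^{\otimes j})$. Let $\mathcal S$ be the set of $s$ with $|l_s|\le2^{j+1}\Gamma$ and all $s_i>N/2$. By Markov's inequality, $\#\mathcal S\ge2^{-j-1}N^j$. Hence
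$$2^{-j-1}N^j\log^j(N/2)\le\sum_{s\in\mathcal S}\sum_vH(s,v)\langle l_s,r_v\rangle\le\pi^j\,2^{j+1}\,\Gamma\,N^j .\qquad∎$$

**Part (a).** Theorem 1 and Lemma 8 give the upper bound, for all $N\ge2$ and all $n$.

For the lower bound we prove a more general statement. If $\ell:=\log\min\{N,\eta n\}\ge C_d$, then
$$R_p\gtrsim_d\frac{\ell^d\sqrt{(p\wedge\ell)(\Lambda\wedge\ell)}}{\eta n}. \tag{12}$$

Let $N_1$ be the largest even integer not exceeding $\min\{N-1,(\eta n)^{1/d}\}$, and put $b=\lfloor(N-1)/N_1\rfloor$. Split $[bN_1]^d$ into $N_1^d$ cubes of side $b$. They cover a fraction at least $4^{-d}$ of the grid.

Given a histogram on $[N_1]^d$ with at most $n$ records, place each record at the lowest corner of the corresponding cube. Pad to exactly $n$ records with copies of $(N,\dots,N)$. Adding or removing a record becomes a replacement. On each cube, $nF_X$ is constant and equals the corresponding count of the small histogram.

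By coarsening we obtain a mechanism for the problem of Theorem 1 with $T=N_1$ and $W=A_{N_1}^{\otimes(d-1)}$. Here $\eta n/D\ge N_1$, so $L_*=\log N_1\asymp_d\ell$. Theorem 1 and Lemma 8 give (12), and hence (a).

**Part (b), lower bound.** Let $k=n\wedge\lceil\log N/\varepsilon\rceil$. For $s\in[N]$, let $X^s$ have $k$ records at $(s,1,\dots,1)$ and the others at $(N,\dots,N)$. The open sup-norm balls of radius $k/(2n)$ around the functions $F_{X^s}$ are disjoint.

Suppose that each $\mathcal M(X^s)$ lands in its own ball with probability at least $6/7$. Group privacy then gives
$$\tfrac17\ge\tfrac67(N-1)e^{-k\varepsilon}\ge\tfrac67\cdot\tfrac1{2e},$$
which is false. Thus $R_\infty\ge k/(14n)\gtrsim1\wedge\log N/(\varepsilon n)$.

If $\ell\ge C_d$, the other term comes from (12). If $\ell<C_d$, then $\log^{d+1}\min\{N,2+\varepsilon n\}$ is bounded and is absorbed by $\log N$.

**Part (b), upper bound.** If $N\le2+\varepsilon n$, use the upper bound from part (a). Otherwise we first compress each axis by the private partition method of [DNRR].

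We use the AboveThreshold algorithm [DR, Theorem 3.23]. It adds $\mathrm{Lap}(2/\varepsilon')$ noise to a threshold and independent $\mathrm{Lap}(4/\varepsilon')$ noise to each of a sequence of sensitivity-1 queries, and stops at the first crossing. It is $\varepsilon'$-DP.

Scan an axis from left to right. Run AboveThreshold on the number of records in the current segment, with $\varepsilon'=\varepsilon/(4d)$ and threshold $\tau=C_d'\log N/\varepsilon$. At a crossing, close the segment and restart with fresh noise. The probability of any outcome factors over its segments, and replacing a record affects at most two factors. So the $d$ partitions together are $\varepsilon/2$-DP.

For $C'_d$ large, with probability at least $1-1/N$ all the noise variables have absolute value at most $\tau/4$. On this event:

- each closed segment contains at least $\tau/2$ records, so each axis has at most $N'=\lfloor2+\varepsilon n\rfloor$ segments;
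- each segment, with its last point removed, contains at most $3\tau/2$ records.

If some axis has more than $N'$ segments, output 0. Otherwise replace each coordinate by the index of its segment, and run the pure mechanism of part (a) on $[N']^d$ with parameter $\varepsilon/2$. Answer the query $t$ using, on each axis $i$, the segments contained in $[1,t_i]$. Truncate the answers to $[0,1]$.

On the event above, this rounding loses at most $3d\tau/2$ records. The expected error is therefore at most
$$O_d\Big(\frac{\log^{d+1}N'}{\varepsilon n}\Big)+\frac{3d\tau}{2n}+\frac1N .$$
Since $1/N\le1/(\varepsilon n)$ and $R_\infty\le1$, part (b) follows. ∎

## 6. Proof of Theorem 3

Recall that $\mathcal W_1(\mu,\mu')=\int_0^1|F_\mu-F_{\mu'}|$. Put $N=\lceil\eta n\rceil$, and identify $j\in[N]$ with the point $(j-1)/N$.

For the upper bound, round the data to this grid, at a cost of at most $1/N$. For measures on the grid, $\mathcal W_1$ is the normalized $\ell_1$ distance between distribution functions. Apply Theorem 2(a) with $d=p=1$, and output a nearest synthetic dataset.

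For the lower bound, restrict to datasets on the grid. Then $F_{e_X}$ is constant on each cell $[(j-1)/N,j/N)$. Given an output measure $\hat\mu$, estimate $F_X(j)$ by the average of $F_{\hat\mu}$ over that cell. The normalized $\ell_1$ error of these estimates is at most $\mathcal W_1(\hat\mu,e_X)$, so Theorem 2(a) applies again. This proves the first statement.

Now let $\delta=0$ and let the records be i.i.d. The upper bound follows from the first statement and
$$\mathbb E\,\mathcal W_1(e_X,\mu)\le\int_0^1\sqrt{F_\mu(1-F_\mu)/n}\le n^{-1/2}.$$
A lower bound of order $n^{-1/2}$ holds even without privacy, by the classical bound for estimating a Bernoulli mean. It suffices when $\varepsilon>1/3$.

Let $\varepsilon\le1/3$. Given a fixed dataset $X$, draw $n$ records from it with replacement and run $\mathcal M$ on them. The expected distance of the output from $e_X$ is at most the worst-case i.i.d. risk of $\mathcal M$. It remains to check that this procedure is $3\varepsilon$-DP, since the first statement then gives the lower bound.

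Consider two neighbouring datasets and an event $E$. Let $B\sim\mathrm{Bin}(n,1/n)$ be the number of times the differing record is drawn. Given $B=0$, the event $E$ has the same probability $a$ under both datasets. Given $B=k$, its probability lies in $[e^{-k\varepsilon}a,\,e^{k\varepsilon}a]$: redraw those $k$ entries from the other records and use group privacy. So the ratio of the two probabilities of $E$ is at most
$$\frac{\mathbb Ee^{\varepsilon B}}{\mathbb Ee^{-\varepsilon B}}\le e^{e^\varepsilon-1}\,e^{\varepsilon}\le e^{3\varepsilon}.\qquad∎$$
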